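# Exact Distance Oracles for Directed Graphs under Any Constant Number of Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any integer $f$ and any $\varepsilon>0$. We show that a weighted directed graph on $n$ vertices can be preprocessed in $O(n^{4+\varepsilon})$ time into an oracle of size $O(n^{2+\varepsilon})$ that reports exact distances after any $f$ edge or vertex failures in constant time. For directed graphs and $f\ge3$, previous exact oracles with polylogarithmic query time needed about $n^f$ space. Even for undirected graphs, such oracles needed $n^{\Omega(f)}$ preprocessing time, and improving this was an open problem of Duan and Ren. The main structural tool is a restoration theorem for directed graphs.

## 1. Introduction

An exact distance oracle with sensitivity $f$ preprocesses a weighted graph $G$. Given vertices $s,t$ and a set $F$ of at most $f$ failures, it returns the distance $d_{G-F}(s,t)$.

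Table lookup gives fast queries for any polynomial-time graph problem after $n^{O(f)}$ preprocessing. Henzinger, Lincoln, Neumann and Vassilevska Williams [HLNV17] showed that the exponent must sometimes grow with $f$. Under SETH, this happens with edge insertions for $ST$-reachability, for counting reachable vertices and for approximating the diameter, unless updates or queries take almost linear time. For distances, their constant-sensitivity lower bounds stop at cubic preprocessing. It has remained open whether exact distances admit fast queries with a preprocessing exponent independent of $f$. In directed graphs this has been open even for the space exponent.

### Previous results

In the table, $f$ is constant, $W$ bounds the integer weights where it appears, and $0\le\mu\le1$.

| Setting | Space | Query | Preprocessing | Source |
|---|---|---|---|---|
| Directed, $f=1$ | $\tilde O(n^2)$ | $O(1)$ | $\tilde O(mn)$ | [DTCR08, BK09] |
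| Directed, $f=2$ | $\tilde O(n^2)$ | $O(\log n)$ | polynomial | [DP09] |
| Directed, $f\ge3$ vertex failures | $\tilde O(n^f)$ | $O(\log n)$ | $n^{\Theta(f)}$ | [DP09] |
| Directed, $f\ge2$ | $O(n^{f+2})$ | $O(1)$ | $O(n^{f+2})$ | [HT26] |
| Directed | $\tilde O(Wn^{2+\mu})$ | $\tilde O(Wn^{2-\mu})$ | $\tilde O(Wn^{\omega+(3-\omega)\mu})$ | [BS19] |
| Directed, unweighted | $\tilde O(n^2)$ | $\tilde O(n)$ | $\tilde O(n^\omega)$ | [KS23] |
| Undirected, edge failures | $O(n^4)$ | $O(1)$ | $n^{\Theta(f)}$ | [DR22] |
| Undirected, edge failures | $O(n^2\log^2(nW))$ | $(\log nW)^{O(f^2)}$ | $n^{\Theta(f)}$ | [DG24] |
| **Directed, edge or vertex failures** | $O(n^{2+\varepsilon})$ | $O(1)$ | $O(n^{4+\varepsilon})$ | **this paper** |

Duan and Pettie [DP09] concluded that going beyond two failures would require a fundamentally different approach. Duan and Ren [DR22] found one for edge failures in undirected graphs, and asked whether their $n^{\Omega(f)}$ preprocessing time could be improved.

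### New results

We use a word RAM in which weights can be added and compared in unit time.

**Theorem 1.** Fix $f\ge1$ and $\varepsilon>0$. Given a simple directed graph with $n$ vertices and nonnegative real weights, a randomized algorithm builds in $O(n^{4+\varepsilon})$ time an oracle of size $O(n^{2+\varepsilon})$ with query time $O(1)$. With high probability, the oracle returns $d_{G-F}(s,t)$ for all vertices $s,t$ and all sets $F$ of at most $f$ edges. It can also list a shortest path in constant time per edge.

The space is optimal up to the factor $n^\varepsilon$, since $\Omega(n^2)$ bits are needed even without failures. The hidden constants depend on $f$ and $\varepsilon$ and are very large.

Standard reductions extend the theorem to any constant-size mixture of changes:

- For vertex failures, split each vertex into an in-copy and an out-copy joined by an edge of weight zero.
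- Replace an undirected edge by two directed edges.
- For edge insertions, query all pairs among $s$, $t$ and the endpoints of the new edges. Then solve the resulting constant-size shortest-path instance.
- A weight change is a deletion followed by an insertion.

Thus the growth of the preprocessing exponent found in [HLNV17] does not occur for exact distances.

The undirected oracles rest on the restoration lemma of Afek et al. [ABKCM02]: a shortest path after $f$ edge failures consists of $O(f)$ edges and shortest paths of $G$. This is false in directed graphs, already for $f=1$. Take a long unit-weight path $P$ and a separate edge $(a,b)$ of weight zero. Add zero-weight edges from every vertex of $P$ to $a$, and from $b$ to every vertex of $P$. When $(a,b)$ fails, $P$ is a shortest path, although none of its edges was one before.

We show that the lemma becomes true if $G$ is replaced by a small family of subgraphs.

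**Theorem 2 (directed restoration).** For every $f$ and $\varepsilon>0$ there is a constant $h$ with the following property. Every simple directed graph with nonnegative weights has a family of $O(n^\varepsilon)$ subgraphs such that, whenever $|F|\le f$ and $t$ is reachable from $s$ in $G-F$, some shortest $s$–$t$ path in $G-F$ is a concatenation of at most $h$ paths, each shortest in one of the subgraphs.

By comparison, replacement path coverings [WY13] use about $L^f$ subgraphs to handle paths with at most $L$ edges.

### Approach

Theorem 2 cuts the answer path into a constant number of pieces (Section 3). As in [DR22], the query looks for a vertex between the first and last pieces and recurses on both sides.

We also use the following idea of [DR22]. Suppose a small stored set $S$ meets every path shorter than the answer. Then either $S$ meets the answer path, or the answer is the shortest path avoiding $S$, which can be stored too. Section 4 computes suitable sets $S$ efficiently.

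To make progress, $S$ must avoid the two ends of the answer path. The oracle of [DR22] achieves this by indexing its sets with four vertices. Section 5 shows that, among sufficiently many nested subpaths, there is always one for which its two endpoints suffice as an index. Section 6 assembles the oracle.

## 2. Preliminaries

Let $G=(V,E)$. Fix an integer $k\ge2$, to be chosen at the end, and let $B=\lfloor n^{1/k}\rfloor+1$. Integers below $n$ have $k$ digits in base $B$. Constants in $O(\cdot)$ and $\tilde O(\cdot)$ may depend on $f$ and $k$, with one exception: **the constant in an exponent $B^{O(f^3)}$ is absolute**.

We write $|P|$ for the length of a walk and $P[u,v]$ for a subpath. In set operations, paths and trees stand for their edge sets. Throughout, $F$ is a set of at most $f$ edges, called *failures*.

**Ties.** Give each edge an independent random secondary weight in $\{1,\dots,n^c\}$, for a large constant $c$, and compare lengths lexicographically. This amounts to an infinitesimal perturbation, and it makes all lengths positive. By the isolation lemma [MVV87] and a union bound, with high probability shortest paths are unique in every graph $G-F$. We assume this from now on.

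An *$F$-path* is a shortest path in $G-F$. Its subpaths are $F$-paths, and we have:

> **(U)** If $P$ is an $F$-path, every other walk with the same endpoints and length at most $|P|$ contains a failure.

### Masks

A *tree* is a rooted subtree of $G$ whose edges all point away from the root (an out-tree) or all point towards it (an in-tree). A path is a special out-tree.

The *rank* of a tree edge is $\lfloor\log_2\sigma\rfloor$, where $\sigma$ is the number of vertices below it. Ranks never decrease towards the root, and an edge has at most one child edge of its own rank. So the edges split into *chains*, which are the maximal directed paths of constant rank. A root path meets $O(\log n)$ chains. This is a variant of heavy-path decomposition.

Number the edges of the tree $0,1,2,\dots$ so that each chain receives consecutive numbers in order. A *pattern* specifies a rank and the values of at most $2f$ digits. The set of tree edges matching a pattern is a *mask*. There are $\tilde O(B^{2f})$ patterns, and each edge matches at most $2^k$ of them. A mask is a cheaply described set that can contain a failure while avoiding a long path.

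Relative to a tree edge $e$, the *level* of another tree edge is the most significant digit position in which their numbers differ. The level is monotone on each side of the number of $e$.

**Lemma 3 (separation).** Let $P$ be an $F$-path. Let $T$ be a tree whose directed paths are shortest paths in some subgraph containing $P$, and let $e\in F\cap T$. Suppose the edges of $P\cap T$ having the rank of $e$ lie on at most $f$ chains. Then $P$ splits into $O(1)$ subpaths, each disjoint from some mask of $T$ that contains $e$.

*Proof.* Deleting $F$ from these chains leaves at most $2f$ failure-free paths. Let $J$ be one of them. Its numbers are consecutive and lie on one side of the number of $e$. So $J$ consists of at most $k$ sections of constant level.

Split $J$ at a vertex between two sections, into an initial part $J'$ and a final part $J''$. List the edges of $P\cap J$ in their order on $P$. Suppose $g\in J'$ is immediately followed in this list by $g'\in J''$. The subpath of $J$ from $g$ to $g'$ is failure-free and no longer than the corresponding subpath of $P$. By (U) they coincide, so $g$ and $g'$ are the two edges at the splitting vertex.

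The list therefore passes from $J'$ to $J''$ at most once, and changes sides at most three times. Hence its level changes at most $3k$ times.

Cut $P$ at all these changes, for all $J$. Each resulting subpath meets each $J$ in at most one level. Take the mask given by the rank of $e$ and the digits of $e$ in these at most $2f$ positions. ∎

**Lemma 4 (landmarks).** Each edge $e$ of a tree $T$ has $O(1)$ vertices, its *landmarks*, with the following property. If a directed path in $T$ avoids $e$ and has no landmark of $e$ as an interior vertex, then it is disjoint from some mask containing $e$.

*Proof.* For each $j\le k$, consider the edges whose numbers agree with that of $e$ in the $j$ leading digits. Take the endpoints of the first and last such edges as landmarks.

On a directed path, the edges having the rank of $e$ are consecutive edges of one chain. If two consecutive ones have different levels, their common vertex is a landmark. So on our path they all have the same level. The rank of $e$ and its digit in that position give the mask. ∎

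After $O(n)$ preprocessing per tree, we can find the landmarks and patterns of an edge in constant time. Using DFS intervals, we can also test in constant time whether an edge lies on a given root path.

## 3. Restoration in directed graphs

We begin with a sparse cover in the style of [AP90]. We will apply it to roundtrip distances, as in [RTZ08].

**Lemma 5.** Let $\rho$ be a metric on $V$, with infinite distances allowed. In $O(n^3)$ time one can find a family of open balls, divided into $kB$ classes of pairwise disjoint balls, and assign at most $k$ *home balls* to each vertex $o$, so that the following holds. For every $L>0$, some home ball of $o$ contains $\{v:\rho(o,v)\le L\}$ and has a center $r$ with $\rho(o,r)<12^kL$.

*Proof.* Let $R_i(v)$ be the distance from $v$ to its $B^i$-th nearest vertex, counting $v$ itself, or $\infty$ if there is none. Thus $R_0=0$ and $R_k=\infty$.

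Fix $0\le i<k$. Call $v$ *padded* if $R_{i+1}(v)>3R_i(v)$. Its *core* is the closed ball of radius $R_i(v)$ around it. Scan the padded vertices in increasing order of $R_i$, keeping a vertex if its core is disjoint from the cores already kept. Each kept vertex $r$ contributes the open ball of radius $R_{i+1}(r)/3$ around $r$, which contains its core. For each padded $o$, some kept $r$ satisfies $\rho(o,r)\le2R_i(o)$. Make its ball a home ball of $o$.

Color these balls greedily in increasing order of radius. Every earlier ball meeting the ball of $r$ lies in $\{v:\rho(r,v)<R_{i+1}(r)\}$, which has fewer than $B^{i+1}$ vertices. The cores are disjoint and have at least $B^i$ vertices each. So $B$ colors suffice for each $i$.

Given $o$ and $L$, take the least $i$ with $R_{i+1}(o)>12^{i+1}L$. Then $R_i(o)\le12^iL$, so $o$ is padded. The center $r$ of its home ball satisfies $\rho(o,r)\le2\cdot12^iL$, and
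$$R_{i+1}(r)\ge R_{i+1}(o)-\rho(o,r)>10\cdot12^iL.$$
Every vertex within distance $L$ of $o$ is within distance $3\cdot12^iL$ of $r$, and so lies in the ball. ∎

The next lemma removes one failure from consideration.

**Lemma 6.** Every spanning subgraph $G'$ of $G$ has a family of $\tilde O(B^{2f+1})$ subsets of $E(G')$ with the following property. Every $F$-path $P\subseteq G'$ splits into $O(1)$ subpaths, each of which either

1. is the unique shortest path between its endpoints in $G'$, or
2. is disjoint from a set of the family that contains a failure.

The sets in case 2 come from a list of $O(1)$ sets that can be identified from $F$ in constant time.

*Proof.* Let $d$ denote distance in $G'$, and apply Lemma 5 to $\rho(u,v)=d(u,v)+d(v,u)$. A vertex on a shortest path from $v$ to $r$, or from $r$ to $v$, is at least as $\rho$-close to $r$ as $v$ is. Hence each ball is spanned by a shortest-path in-tree and a shortest-path out-tree of $G'$ rooted at its center.

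The family has two kinds of sets.

- For each class of balls, each direction (in or out) and each pattern, take the union of the corresponding masks over the balls of the class.
- Give the edges distinct identifiers with $2k$ digits. For each digit position and value, take the edges with that value in that position.

Call a subpath of $P$ *hidden* in a tree if all its vertices belong to the tree and each has a failure on its root path. Call it *fine* if it is the unique shortest path in $G'$, or a single edge, or hidden in one of the two trees of some ball.

*Fine subpaths can be split as required.* If a single edge is not a unique shortest path, then $G'$ contains a failure by (U). One identifier digit separates the edge from this failure.

Now let $W$ be hidden in $T$. Among the failures on root paths of vertices of $W$, let $e$ have the largest rank. Consider an edge $g\in W\cap T$ of that rank. There is a failure $e'$ above $g$, and
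$$\operatorname{rank}(g)\le\operatorname{rank}(e')\le\operatorname{rank}(e).$$
Equality holds throughout, so $g$ is on the chain of $e'$. Thus all such edges lie on at most $f$ chains, and Lemma 3 applies. The other balls of the class contain no vertex of $W$, so each mask from Lemma 3 extends to a suitable set of the family.

*The path $P$ splits into $O(1)$ fine subpaths.* We prove this using only the home balls of tails of failures in the definition of fine. Repeatedly remove the longest fine prefix. Each piece except the last, extended by one edge, is not fine. It therefore suffices to show that $P$ cannot contain $3fk(12^k+2)$ edge-disjoint subpaths that are not fine.

Suppose it does. None of them is a unique shortest path. So by (U), for each such subpath $P[x,y]$, the tail $o$ of some failure satisfies
$$d(x,o)+d(o,y)\le|P[x,y]|.\tag{1}$$
Keep $3k(12^k+2)$ subpaths with the same $o$, and group them into consecutive triples.

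The *span* of a triple is the subpath $P[a,b]$ from the start of its first member to the end of its third. Apply (1) to the first and third members. Every vertex $v$ of the middle member then satisfies
$$d(o,v)\le|P[a,v]|,\qquad d(v,o)\le|P[v,b]|.\tag{2}$$
So $\rho(o,v)\le L$, where $L$ is the length of the span. By Lemma 5, the middle member lies in a home ball of $o$ whose center $r$ satisfies $\rho(o,r)<12^kL$.

Keep $12^k+2$ triples with the same ball. The $12^k$ spans other than the first and the last have total length greater than $\rho(o,r)$.

The middle member of the first triple is not hidden in the in-tree. So it has a vertex $u$ with a failure-free shortest path to $r$. Likewise, the middle member of the last triple has a vertex $v$ with a failure-free shortest path from $r$. Since $P$ is an $F$-path,
$$|P[u,v]|\le d(u,r)+d(r,v)\le d(u,o)+\rho(o,r)+d(o,v).$$
On the other hand, by (2), the part of $P[u,v]$ in the first span has length at least $d(u,o)$, and its part in the last span has length at least $d(o,v)$. The part between them is longer than $\rho(o,r)$. This is a contradiction.

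Finally, every set used is determined by a failure and an identifier position, or by a home ball of the tail of a failure, a direction, and a pattern matched by a failure. These are $O(1)$ choices. ∎

**Proposition 7.** There are a constant $h$ and a family $\mathcal G=\{G_\alpha\}$ of $N=\tilde O(B^{2f^2+f})$ spanning subgraphs with the following property. For every $F$ there is a set $I(F)$ of $O(1)$ indices such that every $F$-path is a concatenation of at most $h$ *pieces*, each the unique shortest path between its endpoints in some $G_\alpha$ with $\alpha\in I(F)$. After $\tilde O(Nn^3)$ preprocessing, and with $\tilde O(Nn^2)$ space, $I(F)$ can be found in constant time.

*Proof.* Start with $G$. Give a subgraph $G'$ the children $G'-X$, for all sets $X$ of Lemma 6, and continue to depth $f$.

Split an $F$-path by Lemma 6, and recurse on each subpath of the second kind in the corresponding child. Each descent removes a failure. A subgraph reached at depth $f$ therefore contains no failure, and in it the subpath is the unique shortest path by (U). Following the constant-size lists of Lemma 6 gives $I(F)$. ∎

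Taking $k$ large proves Theorem 2.

## 4. Candidates and small cuts

Fix a shortest-path out-tree and in-tree at every vertex of every $G_\alpha$. The root paths of the out-trees, including the trivial ones, are the *basic paths*. There are at most $Nn^2$ of them.

Now add a fresh random third component to the edge lengths. This preserves all strict comparisons, and so preserves (U) and Proposition 7. There are $n^{O(1)}$ concatenations of at most $h$ subpaths of basic paths. By a union bound, with high probability:

> **(D)** Two such concatenations of equal length have the same multiset of edges.

A *shortcut* of a path $H$ is a path from $u$ to $v$ that is shorter than $H[u,v]$, where $u$ precedes $v$ on $H$. A basic path $H$ is *tame* if no basic path contains $f+1$ edge-disjoint shortcuts of $H$.

A *candidate* is a walk given as a concatenation of $h$ tame basic paths. The endpoints $r_0,\dots,r_h$ of these paths are its *joints*.

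Every shortcut of an $F$-path contains a failure. The pieces in Proposition 7 are therefore tame basic paths. Padding with trivial paths, we see that **every $F$-path is a candidate**.

Unique shortest paths in one graph are known to have bounded VC-dimension [ADFGW11]. Tameness extends this bound across our family of subgraphs.

**Lemma 8.** The edge sets of the candidates have VC-dimension $O(1)$. All tame basic paths can be identified in $\tilde O(N^2n^4)$ time.

*Proof.* Suppose two tame paths visit $2f+2$ common edges in the same order. They must agree on one of the $2f+1$ gaps between these edges. Otherwise, by (D), one path is shorter on $f+1$ gaps, and the other is not tame.

Let the edge set $D$ be shattered by tame paths. Take a tame $H_1\supseteq D$ and order $D$ along it. Let $D_1$ consist of every second edge of $D$, and take a tame $H_2$ with $H_2\cap D=D_1$. Between any two edges of $D_1$, the path $H_1$ uses an edge outside $H_2$. So $H_2$ visits at most $2f+1$ edges of $D_1$ in increasing order. By the Erdős–Szekeres theorem, it visits some $D_2\subseteq D_1$ with $|D_2|\ge|D_1|/(2f+1)$ in decreasing order.

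Let $D_3$ consist of every second edge of $D_2$, and take a tame $H_3$ with $H_3\cap D=D_3$. Comparing $H_3$ with $H_1$ and with $H_2$ shows that it visits no $2f+2$ edges of $D_3$ in monotone order. Thus $|D_3|\le(2f+1)^2$, and $|D|=O(f^3)$. By the Sauer–Shelah lemma, unions of $h$ tame paths also have bounded VC-dimension.

To test a path $H$ against one out-tree, let $\varphi(v)$ be the length of the root path to $v$ minus the length of the prefix of $H$ ending at $v$. A tree path from $u$ to $v$ is a shortcut exactly when $u$ precedes $v$ on $H$ and $\varphi(v)<\varphi(u)$.

On a root path, a largest set of edge-disjoint shortcuts is found greedily: end a shortcut as early as possible, then restart there. Run this rule down the tree. Keep the vertices of $H$ seen since the last restart in a persistent search tree, ordered along $H$, that supports prefix maxima of $\varphi$. This takes $O(n\log n)$ time for each of the at most $Nn^2\cdot Nn$ pairs of a path and a tree. ∎

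For vertices $x,y$ and an edge set $X$, define the *cost* of a candidate $M$ with joints $r_0,\dots,r_h$ by
$$\operatorname{cost}(M)=d_{G-X}(x,r_0)+|M|+d_{G-X}(r_h,y).\tag{3}$$
The candidate itself may use edges of $X$.

Suppose each joint is restricted to a given vertex set, and let $S$ be a set of $O(1)$ edges. We can find the cheapest permitted candidate avoiding $S$ in $O(Nn^2)$ time. First tabulate the shortest tame basic path avoiding $S$ between every two vertices. Then run a dynamic program over the $h+1$ joints. A forward and a backward pass also give, for every $j$ and $v$, the least cost when the restriction on $r_j$ is replaced by $r_j=v$.

**Lemma 9.** Fix $x,y,X$, restrictions on the joints, an edge set $Y$ and a constant $c$. Let the *value* of an edge set be the least cost of a permitted candidate avoiding it, or $\infty$ if there is none. In $\tilde O(Nn^2)$ time we can find $S\subseteq Y$ of size at most a constant $\kappa(c)$ such that, with high probability, its value is at least that of every subset of $Y$ of size at most $c$.

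*Proof.* We use iterative reweighting [Cla95, BG95]. The net theorem [HW87] states the following for a set system of VC-dimension $d$, any distribution and any $\eta>0$. A random sample whose size depends only on $d$ and $\eta$ meets all sets of measure greater than $\eta$, with probability at least $1/2$. Let $\kappa(c)$ be this size for the candidates and $\eta=1/(2c)$.

Assume $Y\neq\emptyset$, and give each of its edges mass 1. In each of $O(\log n)$ rounds, sample $\kappa(c)$ edges in proportion to mass, and find the cheapest permitted candidate $M$ avoiding them. If none has finite cost, return the sample. If $M\cap Y$ has at most a $1/(2c)$ fraction of the mass, double the masses of its edges. At the end, return the sample of largest value.

Each round returns or doubles with probability at least $1/2$. So, with high probability, a run that does not return early has $q>6c\ln|Y|$ doublings.

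Suppose some $S^*\subseteq Y$ with $|S^*|\le c$ has larger value than every sample. Then it meets every candidate found, so one of its edges has mass at least $2^{q/c}$. But the total mass is at most $|Y|e^{q/(2c)}<2^{q/c}$, a contradiction. ∎

## 5. Cuts indexed by two vertices

A sequence of paths $W_1\supseteq W_2\supseteq\cdots$ is *nested* if each is a subpath of the previous one. Equal paths are allowed.

**Proposition 10.** There is a constant $C$ and a randomized procedure that, given vertices $x,y$ and $U\subseteq E$, computes a list $\mathcal L(x,y,U)$ in $n^2B^{O(f^3)}$ time. The list consists of $B^{O(f^3)}$ subsets of $U$, each of size $O(1)$. With high probability, the following holds over polynomially many calls.

Let $F\subseteq U$, and let $W_1\supseteq\dots\supseteq W_C$ be nested $F$-paths, where $W_t$ goes from $x_t$ to $y_t$. Suppose all the lists $\mathcal L(x_t,y_t,U)$ have been computed. Then for some $t<C$, the list $\mathcal L(x_t,y_t,U)$ contains a set that

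- is disjoint from $W_t\setminus W_{t+1}$, and
- meets every $x_t$–$y_t$ candidate shorter than $W_t$.

The procedure does not know $F$. It guesses a growing set $X$ that captures the failures one at a time. The key is that many of the nested paths will make the *same* guess. Lemma 3 then lets this guess avoid the differences between them.

### The procedure

Once and for all, sample $h+1$ independent hierarchies
$$V=A^j_0\supseteq A^j_1\supseteq\dots\supseteq A^j_k=\emptyset\qquad(0\le j\le h).$$
For $1\le i<k$, the set $A^j_i$ keeps each vertex of $A^j_{i-1}$ independently with probability $1/B$. For $a\in\{0,\dots,k\}^{h+1}$, let $\mathcal M_a$ be the set of candidates with $r_j\in A^j_{a_j}$ for all $j$. Write $\mathbf 1_j$ for the $j$-th unit vector.

Define constants
$$c_t=f+(h+1)\sum_{1\le s<t}\kappa(c_s).$$
Let $\operatorname{Cut}(X,a,t)$ be the set returned by Lemma 9 for $x,y,X$, the candidates $\mathcal M_a$, the ground set $Y=X\cap U$ and $c=c_t$. We assume that all calls to Lemma 9 succeed. Let $\Delta=\Theta(B\log n)$, with a sufficiently large constant.

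Start by *exploring* $X=\emptyset$ at depth 0. To explore a set $X$, first add $\operatorname{Cut}(X,0,t)$ to the list for every $t\le C$. If the depth is less than $f$, also do the following for every $t\le C$ and every $a\in\{0,\dots,k-1\}^{h+1}$.

1. Let $S=\bigcup_j\operatorname{Cut}(X,a+\mathbf 1_j,t)$.
2. For each $j$, order the vertices $v\in V$ by the least cost of a candidate that avoids $S$, has $r_j=v$, and has $r_{j'}\in A^{j'}_{a_{j'}}$ for all $j'\ne j$. The $j$-th *shortlist* consists of the first $\Delta$ members of $A^j_{a_j}$ in this order.
3. Collect the following paths.
   - For each basic path $H$ from a vertex of shortlist $j-1$ to a vertex of shortlist $j$, where $1\le j\le h$, collect a shortest path $H^+$ with the same endpoints in $(G-X)\cup H$.
   - For each $r$ in shortlist 0, take a shortest-path in-tree of $r$ in $G-X$. Collect the chains met by its path from $x$.
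   - For each $r$ in shortlist $h$, take a shortest-path out-tree of $r$ in $G-X$. Collect the chains met by its path to $y$.
4. Regard each collected path as a tree in its own right. For every two of its masks $Y_1,Y_2$, possibly equal, explore $X\cup(Y_1\cap Y_2)$ at the next depth.

Ties are broken by fixed rules. In particular, $H^+$ depends only on $(H,X)$, and the trees depend only on $(r,X)$.

Each explored set has $\tilde O(NB^{4f+2})$ children, and the depth is $f$. This gives the stated list size and running time.

### The shortlists are long enough

With high probability, every order formed in step 2 has the following property:

> **(S)** A prefix of the order that contains no vertex of $A^j_{a_j+1}$ contains at most $\Delta$ vertices of $A^j_{a_j}$.

For $a_j=k-1$, this follows from a Chernoff bound, since $A^j_{k-1}$ has expected size less than $B$.

Otherwise, fix $x,y,X,S,a,j$. The order is then independent of the $j$-th hierarchy, and it violates (S) with probability at most $(1-1/B)^\Delta$. There are $n^{O(1)}$ possible sets $S$, as they have constant size. There are also only $n^{O(1)}$ possible sets $X$ over all outcomes of the sampling. Indeed, each of the at most $f$ extensions is specified by a basic path or by a root, a direction and an edge, together with two patterns. A union bound proves (S).

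### Proof of Proposition 10

Call a subsequence of the nested paths *$p$-good* if there is a set $X$ such that

- $X$ is explored at depth $p$ in the call for every path of the subsequence;
- $|F\cap X|\ge p$;
- $X$ is disjoint from $W_{\rm first}\setminus W_{\rm last}$, the difference between the first and last paths of the subsequence.

The whole sequence is 0-good. We prove the following claim for a constant $\gamma$ that **does not depend on $C$**.

*Claim.* Suppose there is a $p$-good subsequence of length $q\ge2$. Then either the conclusion of the proposition holds, or $p<f$ and there is a $(p+1)$-good subsequence of length at least $q/\gamma-\gamma$.

For a sufficiently large constant $C$, at most $f+1$ applications of the claim prove the proposition.

To prove the claim, renumber the subsequence as $W_1,\dots,W_q$. Write $\operatorname{cost}_t$ for (3) with endpoints $x_t,y_t$. Since $W_t\setminus W_{t+1}$ avoids $X$, every candidate $M$ satisfies
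$$\operatorname{cost}_{t+1}(M)<|W_{t+1}|\quad\Longrightarrow\quad\operatorname{cost}_t(M)<|W_t|.\tag{4}$$

Say that a vector $a$ is *blocked at $t$* if some subset of $X\cap U$ of size at most $c_t$ meets every $M\in\mathcal M_a$ with $\operatorname{cost}_t(M)<|W_t|$. In that case $\operatorname{Cut}(X,a,t)$, computed for $x_t,y_t$, meets all these candidates too. By (4), the set of blocked vectors can only grow with $t$.

**Case 1: the zero vector is blocked at some $t<q$.** Then $\operatorname{Cut}(X,0,t)$ meets every $x_t$–$y_t$ candidate shorter than $W_t$. It lies in $X$, so it avoids $W_t\setminus W_{t+1}$. It therefore also avoids the difference between $W_t$ and its successor in the original sequence. The conclusion of the proposition holds.

If $F\subseteq X$, we are in this case. Indeed, a candidate of cost less than $|W_1|$ extends through $G-X$ to an $x_1$–$y_1$ walk shorter than $W_1$. By (U) this walk contains a failure, which must lie on the candidate. So $F$ blocks the zero vector at $t=1$. In the remaining case we thus have $p<f$.

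**Case 2: the zero vector is blocked at no $t<q$.** There are $(k+1)^{h+1}$ vectors. Hence the blocked set is constant on an interval $[t_0,t_1]$ that contains a constant fraction of the indices $1,\dots,q-1$. We may assume $t_0<t_1$, since otherwise the claimed length bound is vacuous for large $\gamma$.

Choose a coordinatewise maximal vector $a$ that is not blocked on this interval. Every coordinate of $a$ is below $k$, since otherwise $\mathcal M_a$ would be empty. Each $a+\mathbf 1_j$ is blocked.

*A common candidate.* For $t_0\le t<t_1$, let $S_t$ be the set from step 1 in the call for $x_t,y_t$, with parameters $X,a,t$. The set
$$(F\cap X)\cup\bigcup_{t_0\le t<t_1}S_t$$
lies in $X\cap U$ and has size at most $c_{t_1}$. Since $a$ is not blocked at $t_1$, some $M\in\mathcal M_a$ avoids this set and has $\operatorname{cost}_{t_1}(M)<|W_{t_1}|$. By (4), $\operatorname{cost}_t(M)<|W_t|$ throughout the interval.

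Fix $t\in[t_0,t_1)$ and $j$. In the order of step 2, consider the prefix of vertices whose least cost is below $|W_t|$. It contains the joint $r_j$ of $M$. It contains no vertex of $A^j_{a_j+1}$, because $S_t$ meets every candidate in $\mathcal M_{a+\mathbf 1_j}$ of cost below $|W_t|$. By (S), $r_j$ is on shortlist $j$. So all joints of $M$ are shortlisted for all these $t$.

*A common new failure.* Let $H_1,\dots,H_h$ be the basic paths of $M$. For each $t\in[t_0,t_1)$, form the following walk. It follows the in-tree of $r_0$ in $G-X$ from $x_t$, then the paths $H_1^+,\dots,H_h^+$, and then the out-tree of $r_h$ in $G-X$ to $y_t$.

Its length is at most $\operatorname{cost}_t(M)<|W_t|$, so it contains a failure $e$. All its edges in $X$ belong to $M$, and $M$ avoids $F\cap X$. Hence $e\notin X$.

The edge $e$ lies on a path $H$ collected in step 3. This is either some $H_j^+$ or the chain of $e$ in one of the two trees. There are at most $f(h+2)$ possible pairs $(e,H)$. Keep the indices $t$ that give the most frequent pair.

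*A common extension of $X$.* The difference between the first and last remaining paths consists of a prefix and a suffix. Both are $F$-paths in $G-X$. The path $H$ is shortest in a graph containing $G-X$. Viewed as a tree, it has at most one chain of each rank.

Lemma 3 therefore splits the prefix and the suffix into $O(1)$ parts, each disjoint from some mask of $H$ containing $e$. For a constant fraction of the remaining indices, all the $x_t$ lie in one part of the prefix and all the $y_t$ lie in one part of the suffix. Let $Y_1,Y_2$ be the masks for these two parts. The set $X\cup(Y_1\cap Y_2)$ shows that these indices form a $(p+1)$-good subsequence.

The losses in length depend only on $f,k,h$. This proves the claim and the proposition. ∎

## 6. The oracle

### What is stored

Store the structure of Proposition 7 and the trees of Section 4, together with their distances, landmarks and DFS intervals.

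Now fix indices $\alpha,\beta$ and vertices $x,y$. Let $T_x^+$ be the out-tree of $x$ in $G_\alpha$, and let $T_y^-$ be the in-tree of $y$ in $G_\beta$. We need two definitions.

- A *guard* of a tree $T$ is either $E$, or the union of $E\setminus T$ with at most $f$ masks of $T$. An *$F$-guard* is either $E$, or a guard obtained by choosing, for each failure in $T$, one mask containing it. There are $O(1)$ $F$-guards, and each contains $F$. Guards are named by their patterns.
- Let $z$ have depth $D$ in a tree, counted in edges. A *rounding* of $z$ is an ancestor whose depth, for some $0\le i<k$, is a multiple of $B^i$ greater than $D-B^{i+1}$. There are at most $kB$ roundings, and $z$ itself is one of them.

We build three lists $\mathcal S_0\subseteq\mathcal S_1\subseteq\mathcal S_2$. As in [DG24], vertices that appear in stored sets serve as inexpensive extra indices.

Let $\mathcal S_0=\mathcal L(x,y,E)$. Given $\mathcal S_\ell$, consider all endpoints of edges that appear in its sets. Let $Z_\ell^+$ consist of $x$ and their roundings in $T_x^+$. Let $Z_\ell^-$ consist of $y$ and their roundings in $T_y^-$. Obtain $\mathcal S_{\ell+1}$ by adding to $\mathcal S_\ell$ all the lists
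$$\mathcal L\Big(x,\,y,\,\big(\Gamma\setminus T_x^+[x,z]\big)\cap\big(\Gamma'\setminus T_y^-[z',y]\big)\Big),\tag{5}$$
where $\Gamma$ is a guard of $T_x^+$, $\Gamma'$ is a guard of $T_y^-$, $z\in Z_\ell^+$ and $z'\in Z_\ell^-$. All three lists have size $B^{O(f^3)}$.

With each $S\in\mathcal S_2$, store a shortest $x$–$y$ candidate $Q_S$ avoiding $S$. This takes $O(h)$ words. Put $|Q_S|=\infty$ if there is no such candidate.

Finally, we support the following operation.

> $\operatorname{Best}(\ell,\Gamma,\Gamma',x',y')$: among the sets $S\in\mathcal S_\ell$ that lie in $\Gamma\cap\Gamma'$ and avoid both $T_x^+[x,x']$ and $T_y^-[y',y]$, return one that maximizes $|Q_S|$, if there is one.

This can be done in constant time. An edge of $T_x^+$ lies on $T_x^+[x,x']$ exactly when the DFS number of $x'$ falls in the interval of that edge. The edges appearing in $\mathcal S_2$ thus divide the DFS numbers into $B^{O(f^3)}$ ranges, and the answer depends on $x'$ only through its range. A $B$-ary trie on the range boundaries has size $B^{O(f^3)}$ and finds the range in $O(k)$ steps. The same holds for $y'$. We tabulate the answer for each $\ell$, each pair of guards and each pair of ranges.

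Over all $\alpha,\beta,x,y$, and including Sections 3 and 4, the space is $n^2B^{O(f^3)}$ and the preprocessing time is $n^4B^{O(f^3)}$. Choosing $k$ to be a sufficiently large multiple of $f^3/\varepsilon$ gives the bounds in Theorem 1.

### The query

Given $F$ and $\alpha$, a *step* from $x$ leads to $x$ itself, or to a landmark in $T_x^+$ of a failure in $T_x^+$. Given $\beta$, *reverse steps* from $y$ are defined in the same way using $T_y^-$. Let $K=2kC^3$.

The query returns $\operatorname{Dist}(s,t,h)$. Here $\operatorname{Dist}(u,v,p)$ is the least of the following values, or $\infty$ if there are none.

1. For each $\alpha\in I(F)$: the length of $T_u^+[u,v]$, if this path exists and avoids $F$.
2. If $p\ge2$, enumerate all choices of
   - $\alpha,\beta\in I(F)$ and $\ell\in\{0,1,2\}$;
   - a vertex $x$ within $K$ steps of $u$, and a step from $x$ to some $x'$;
   - a vertex $y$ within $K$ reverse steps of $v$, and a reverse step from $y$ to some $y'$;
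   - $F$-guards $\Gamma$ of $T_x^+$ and $\Gamma'$ of $T_y^-$.

   For each choice, look up $S=\operatorname{Best}(\ell,\Gamma,\Gamma',x',y')$ in the structure for $(\alpha,\beta,x,y)$. If it exists, include
   - (a) the length of the walk $T_u^+[u,x]\circ Q_S\circ T_v^-[y,v]$, if this walk exists and avoids $F$;
   - (b) $\operatorname{Dist}(u,z,p-1)+\operatorname{Dist}(z,v,p-1)$, for each endpoint $z$ of an edge of $S$.

Each walk tested consists of $O(1)$ root paths, so it can be checked against $F$ in constant time. Each call does $O(1)$ work and makes $O(1)$ recursive calls, and the recursion depth is at most $h$. The query time is therefore $O(1)$.

Every finite value is the length of a walk in $G-F$, so the query never underestimates. By Proposition 7, it remains to prove the following.

**Lemma 11.** Let $P$ be an $F$-path from $u$ to $v$ that consists of at most $p$ pieces as in Proposition 7, where $1\le p\le h$. Then $\operatorname{Dist}(u,v,p)=|P|$.

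*Proof.* We use induction on $p$. A single piece is found by rule 1.

Otherwise, let the first piece be $P[u,b]$, the unique shortest path in $G_\alpha$. Let the last piece be $P[b',v]$, the unique shortest path in $G_\beta$. Here $\alpha,\beta\in I(F)$, and possibly $b=b'$. Suppose for a contradiction that $\operatorname{Dist}(u,v,p)>|P|$.

Put $x_0=u$. Let $x_{i+1}$ be the last vertex of $P[x_i,b]$ that can be reached in one step from $x_i$. The path $P[x_i,b]$ is a root path of $T_{x_i}^+$, and it has no landmark of a failure after $x_{i+1}$. By Lemma 4, some $F$-guard $\Gamma_i$ of $T_{x_i}^+$ is disjoint from $P[x_{i+1},b]$.

Symmetrically, define $y_0=v,y_1,\dots$ on the last piece, with $F$-guards $\Gamma'_j$ of $T_{y_j}^-$ that are disjoint from $P[b',y_{j+1}]$.

For a *cell* $(i,j)$ with $0\le i,j<K$, let $W_{ij}=P[x_i,y_j]$. The lists of the cell are those stored for $(\alpha,\beta,x_i,y_j)$. Call a set $S$ in these lists *useful* if it avoids $P[x_i,x_{i+1}]$ and $P[y_{j+1},y_j]$, and $|Q_S|\ge|W_{ij}|$. We first show:

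> **(∗)** Let $\Gamma\in\{E,\Gamma_i\}$ and $\Gamma'\in\{E,\Gamma'_j\}$. If $\mathcal S_\ell$ contains a useful subset of $\Gamma\cap\Gamma'$, then it contains one that has an edge on $P[x_{i+1},b]$ or on $P[b',y_{j+1}]$.

Indeed, the query examines $S=\operatorname{Best}(\ell,\Gamma,\Gamma',x_{i+1},y_{j+1})$, which is useful by maximality.

Suppose $S$ avoids $W_{ij}$. Since $W_{ij}$ is a candidate, $|Q_S|=|W_{ij}|$. By (D), $Q_S$ has the same edges as $W_{ij}$, so rule 2(a) finds $|P|$.

Suppose instead that $S$ has an edge on $P[b,b']$. An endpoint of this edge splits $P$ into two paths with at most $p-1$ pieces each. By induction, rule 2(b) finds $|P|$.

Both outcomes contradict our assumption, which proves (∗). We now apply Proposition 10 three times.

*First application.* Divide the $K\times K$ cells into $(K/C)^2$ blocks of size $C\times C$. The diagonal of each block gives a nested sequence of $C$ paths. By Proposition 10 with $U=E$, some cell of each block has a useful set in $\mathcal S_0$. By (∗), some set in $\mathcal S_0$ for that cell has an edge on $P[x_{i+1},b]$ or on $P[b',y_{j+1}]$.

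By symmetry, assume that the first alternative holds for at least half of these cells. Then some row $i$ contains at least $K/(2C^2)=kC$ such cells.

Let $D_0$ be the depth of $x_{i+1}$ in $T_{x_i}^+$. For each of these cells, take an endpoint of its edge on $P[x_{i+1},b]$, and let $D\ge D_0$ be its depth. Let $m\le k-1$ be largest such that $[D_0,D]$ contains a multiple of $B^m$. Then $D-D_0<B^{m+1}$.

Let $z$ be the vertex of $P[x_{i+1},b]$ whose depth is the least multiple of $B^m$ that is at least $D_0$. It is a rounding of the chosen endpoint, so $z\in Z_0^+$ for this cell. Within row $i$, the vertex $z$ depends only on $m$. Hence $C$ cells of the row share the same $z$.

*Second application.* Put $U=\Gamma_i\setminus P[x_i,z]$. This set contains $F$ and is disjoint from $P[x_i,b]$. For each of the $C$ cells $(i,j)$, the list $\mathcal L(x_i,y_j,U)$ is part of $\mathcal S_1$: in (5), take $\Gamma'=E$ and $z'=y_j$.

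The paths of these cells are nested. Proposition 10 gives one such cell $(i,j)$ and a set $S\subseteq U$ in its list $\mathcal S_1$ that avoids $P[y_{j+1},y_j]$ and has $|Q_S|\ge|W_{ij}|$. This set is useful and lies in $\Gamma_i$.

Apply (∗) with $\Gamma=\Gamma_i$ and $\Gamma'=E$. Since $\Gamma_i$ avoids $P[x_{i+1},b]$, some set in $\mathcal S_1$ has an edge on $P[b',y_{j+1}]$. An endpoint $z'$ of this edge belongs to $Z_1^-$.

*Third application.* Put $U'=U\cap(\Gamma'_j\setminus P[z',y_j])$. This set contains $F$ and is disjoint from both $P[x_i,b]$ and $P[b',y_j]$. Since $z\in Z_0^+\subseteq Z_1^+$, the list $\mathcal L(x_i,y_j,U')$ is part of $\mathcal S_2$.

Apply Proposition 10 to $C$ copies of $W_{ij}$. It gives a useful subset of $\Gamma_i\cap\Gamma'_j$ in $\mathcal S_2$. But no subset of $\Gamma_i\cap\Gamma'_j$ has an edge on $P[x_{i+1},b]$ or on $P[b',y_{j+1}]$. This contradicts (∗). ∎

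The optimal walk found by the query is a concatenation of $O(1)$ stored root paths, so its edges can be listed in constant time each. The random events we used are (U), (D), (S) and the success of the calls to Lemma 9. They all concern the preprocessing, and together they imply that every query is answered correctly. This completes the proof of Theorem 1. ∎

## 7. Open problems

We do not know whether the preprocessing time can be reduced to $n^{3+\varepsilon}$. It is also open whether $\tilde O(n^2)$ space and polylogarithmic query time can be achieved together in directed graphs for $f\ge3$, and whether the query time can be made polynomial in $f$.

## References

- [ABKCM02] Y. Afek, A. Bremler-Barr, H. Kaplan, E. Cohen, M. Merritt. Restoration by path concatenation: fast recovery of MPLS paths. *Distributed Computing*, 2002.
- [ADFGW11] I. Abraham, D. Delling, A. Fiat, A. Goldberg, R. Werneck. VC-dimension and shortest path algorithms. ICALP 2011.
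- [AP90] B. Awerbuch, D. Peleg. Sparse partitions. FOCS 1990.
- [BG95] H. Brönnimann, M. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete & Computational Geometry*, 1995.
- [BK09] A. Bernstein, D. Karger. A nearly optimal oracle for avoiding failed vertices and edges. STOC 2009.
- [BS19] J. van den Brand, T. Saranurak. Sensitive distance and reachability oracles for large batch updates. FOCS 2019.
- [Cla95] K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *Journal of the ACM*, 1995.
- [DG24] D. Dey, M. Gupta. Nearly optimal fault tolerant distance oracle. STOC 2024. arXiv:2402.12832.
- [DP09] R. Duan, S. Pettie. Dual-failure distance and connectivity oracles. SODA 2009.
- [DR22] R. Duan, H. Ren. Maintaining exact distances under multiple edge failures. STOC 2022. arXiv:2111.03360.
- [DTCR08] C. Demetrescu, M. Thorup, R. Chowdhury, V. Ramachandran. Oracles for distances avoiding a failed node or link. *SIAM Journal on Computing*, 2008.
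- [HLNV17] M. Henzinger, A. Lincoln, S. Neumann, V. Vassilevska Williams. Conditional hardness for sensitivity problems. ITCS 2017. arXiv:1703.01638.
- [HT26] K. Harada ⓡ T. Terao. A simple optimal algorithm for directed multi-failure replacement paths. arXiv:2611.29061, 2026.
- [HW87] D. Haussler, E. Welzl. ε-nets and simplex range queries. *Discrete & Computational Geometry*, 1987.
- [KS23] A. Karczmarz, P. Sankowski. Sensitivity and dynamic distance oracles via generic matrices and Frobenius form. FOCS 2023.
- [MVV87] K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 1987.
- [RTZ08] L. Roditty, M. Thorup, U. Zwick. Roundtrip spanners and roundtrip routing in directed graphs. *ACM Transactions on Algorithms*, 2008.
- [WY13] O. Weimann, R. Yuster. Replacement paths and distance sensitivity oracles via fast matrix multiplication. *ACM Transactions on Algorithms*, 2013.
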